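\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Determinants of Laplacians, Selberg zeta function, and isospectral finiteness for hyperbolic surfaces with arbitrary conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Selberg zeta function for every closed oriented hyperbolic surface with conical singularities, with no restriction on the genus or on the number and angles of the singularities. It is an Euler product over closed geodesics times an explicit Fredholm determinant built from saddle connections. We prove that it coincides with $\det(\Delta+s(s-1))$ up to explicit factors.

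We then show that at most finitely many hyperbolic surfaces with conical singularities and polygonal boundary have a given spectrum. In particular, Dirichlet and Neumann isospectral sets of hyperbolic polygons are finite.
\end{abstract}

\section{Introduction and main results}
\subsection{Introduction}

The spectral geometry of a smooth closed hyperbolic surface rests on the Selberg trace formula~\cite{Selberg}. The formula identifies the determinant of the Laplacian with a value of the Selberg zeta function~\cite{DP,Sarnak,Voros}. It also gives McKean's theorem that isospectral sets are finite~\cite{McKean}, whereas for general smooth metrics the determinant gives compactness~\cite{OPS}. Both results extend to orbifolds, where every cone angle is $2\pi/m$ with an integer $m$; see~\cite{Koyama,DS}. For other angles the surface is not a quotient of the hyperbolic plane, and Selberg's method does not apply.

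The determinant itself depends analytically on the angles. For spheres with three conical singularities it was found in closed form by Kalvin~\cite{Kalvin}, who pointed to special values of the Selberg zeta function as an application; see also~\cite{KalvinBolza,KalvinPolygons}. In this paper we construct the zeta function for all angles and all genera, prove the determinant formula, and extend McKean's theorem.

A cone point with non-integer $m$ diffracts waves, as described by Sommerfeld~\cite{Sommerfeld}. Leading contributions of closed diffractive geodesics to the wave trace were computed in~\cite{BPS,Hillairet,FW,FHH}. Expansions of the Green function in iterated Sommerfeld integrals are due, in the Euclidean plane, to \v S\v tov\'\i\v cek~\cite{Stovicek} and Hannay and Thain~\cite{HT}, and our starting point is a hyperbolic version of them. A Fredholm determinant for the Dirac operator with two branch points in the hyperbolic disk appears in~\cite{Lisovyy}. To integrate the expansion over a closed surface, we write the diagonal of the Green function as the divergence of a vector field made of Killing fields. This field jumps only across closed orbits.

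On the inverse problem, U\c car~\cite{Ucar} proved that the heat invariants determine the angles of a hyperbolic polygon. Since non-congruent isospectral hyperbolic polygons exist~\cite{GW}, finiteness cannot be improved to uniqueness. The obstacle to finiteness is that diffractive contributions have both signs, so orbits of equal length may cancel. We continue each contribution analytically in the length variable down to length zero. There an orbit running back and forth along a saddle connection produces a singularity of definite sign. The idea that orbits are linked by such a continuation is familiar from the work of Berry and Howls~\cite{BH}.

Subsection~\ref{Main} states the results. The Green function is constructed in Section~\ref{SecG}, and the determinant formula is proved in Section~\ref{SecD}. Section~\ref{SecC} deals with cancellations and Section~\ref{SecI} with finiteness. The contribution of a single cone is evaluated in Appendix~\ref{App}.

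\subsection{Preliminaries and main results}\label{Main}

Let $M$ be a closed connected oriented surface of genus $g$ and area $|M|$, with a metric of curvature $-1$ having $n$ conical singularities of orders $\beta_j>-1$, $\beta_j\ne0$. We write the angles as $2\pi(\beta_j+1)=2\pi/m_j$. Let $\Delta\geq0$ be the Friedrichs Laplacian. Its determinants are zeta-regularized.

Let $P$ be the set of cone points with $m_j\notin\Z$. Through the other cone points geodesics are continued by lifting to the local $m_j$-fold cover. A \emph{closed geodesic} is a periodic orbit of the resulting flow on the unit tangent bundle of $M\setminus P$. A \emph{saddle connection} is an oriented geodesic segment that meets $P$ exactly at its two ends.

A \emph{chain} $c=(\sigma_1,\dots,\sigma_k)$ is a sequence of $k=k(c)\geq1$ saddle connections such that $\sigma_{j+1}$ starts where $\sigma_j$ ends, with $\sigma_{k+1}=\sigma_1$. Let $\ell_j$ be the length of $\sigma_j$ and $L(c)=\sum\ell_j$. Let $\theta_j$ be the counterclockwise angle from the reverse of $\sigma_j$ to $\sigma_{j+1}$, taken modulo the cone angle.

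To a point of $P$ with angle $2\pi/m$ we attach the Sommerfeld kernel
\begin{equation}\label{D}
D(w)=\frac m{4\pi}\Bigl(\cot\frac{m(w-\pi)}2-\cot\frac{m(w+\pi)}2\Bigr).
\end{equation}
It has simple poles with residues $\pm1/2\pi$ at $w\equiv\pm\pi$, and decays like $e^{-m|\Im w|}$. An angle $\theta\equiv\pm\pi$ is called \emph{geometric}. For such an angle, $D(\theta+iu)$ stands for the distribution $D(\pm(\pi+0)+iu)$ in $u\in\R$. Put
$$
a_\ell=\begin{pmatrix}\cosh\frac\ell2&\sinh\frac\ell2\\ \sinh\frac\ell2&\cosh\frac\ell2\end{pmatrix},\qquad
b_u=\begin{pmatrix}e^{u/2}&0\\0&e^{-u/2}\end{pmatrix}.
$$
Define $\Phi(u)\geq L(c)$ by $2\cosh(\Phi/2)=\tr(b_{u_k}a_{\ell_k}\cdots b_{u_1}a_{\ell_1})$, and set
\begin{equation}\label{Ic}
I_c(s)=\int_{\R^k}\frac{e^{-s\Phi(u)}}{1-e^{-\Phi(u)}}\prod_{j=1}^kD(\theta_j+iu_j)\,du .
\end{equation}
Here and below each $D$ is the kernel of the vertex at which its angle is measured. The Selberg zeta function of $M$ is
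\begin{equation}\label{Z}
Z(s)=\prod_\gamma\prod_{l=0}^\infty\bigl(1-e^{-(s+l)\ell_\gamma}\bigr)\cdot\exp\Bigl(-\sum_c\frac{I_c(s)}{k(c)}\Bigr),
\end{equation}
where $\gamma$ runs over the closed geodesics and $\ell_\gamma$ is the primitive period. For an orbifold there are no chains, and~\eqref{Z} is Selberg's product. Finally, introduce the double gamma function
$$
\log\Gamma_m(s)=\partial_z\Big|_{z=0}\sum_{p\in\Z}\sum_{l\geq0}(s+l+m|p|)^{-z}.
$$
Its reciprocal is entire, with zeros at $s=-l-m|p|$.

\begin{theorem}[Determinant formula]\label{T1}
The product and the series in~\eqref{Z} converge absolutely for large $\Re s$. The last factor in~\eqref{Z} is the Fredholm determinant $\det(1-\mathcal U_s)$ of the trace class operator~\eqref{U}, and
\begin{equation}\label{det}
\det\bigl(\Delta+s(s-1)\bigr)=Z(s)\,e^{-\frac{|M|}{2\pi}(s-\frac12)^2}\,\frac{\Gamma_1(s)^{2g-2+n}}{\prod_{j=1}^n\Gamma_{m_j}(s)} .
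\end{equation}
\end{theorem}

\begin{corollary}[Functional equation, zeros, and special value]\label{C1}
The function $Z$ is meromorphic in $\mathbb C$, and $Z\,\Gamma_1^{2g-2+n}/\prod\Gamma_{m_j}$ is entire and invariant under $s\mapsto1-s$. The zeros of $Z$ in $\Re s>0$ are the points where $s(1-s)$ is an eigenvalue of $\Delta$, so they lie on $\Re s=\frac12$ or in $(0,1]$. With the zero eigenvalue excluded,
$$
\det\Delta=Z'(1)\,e^{-|M|/8\pi}\,\Gamma_1(1)^{2g-2+n}\Big/\prod\Gamma_{m_j}(1).
$$
\end{corollary}

For $g=0$ and $n=3$, the formula for $\det\Delta$ in~\cite[Corollary 1.3]{Kalvin} therefore gives $Z'(1)$ in closed form for all hyperbolic triples of angles.

By a \emph{hyperbolic polygonal surface} we mean a compact connected orientable surface $\Omega$ of curvature $-1$, with finitely many conical singularities and with piecewise geodesic boundary, possibly empty. All positive cone and corner angles are allowed. We impose either the Dirichlet or the Neumann condition on the whole boundary.

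\begin{theorem}[Finiteness of isospectral sets]\label{T2}
Up to isometry, at most finitely many hyperbolic polygonal surfaces have a given spectrum of the Friedrichs Laplacian.
\end{theorem}

\section{Green function}\label{SecG}

If $\partial\Omega\neq\emptyset$, we work on the double $M$ of $\Omega$. Throughout, $\iota$ is either the identity of $M$, in which case $\eps=1$, or the reflection of a double, in which case $\eps=-1$. An \emph{$\iota$-chain} is defined as a chain, but with $\sigma_{k+1}=\iota\sigma_1$.

\subsection{Convergence of the zeta function}

For $r\geq0$ put $w_r(t)=\cosh r+\sinh r\cosh t$, and define $T_r$ by $\tanh\frac{T_rt}2=e^{-r}\tanh\frac t2$. Then $T_r'=1/w_r$. Write $\langle f\rangle=\int_\R f\,dt$ and
$$
A_rf(t)=w_r(t)^{-s}f(T_rt),\quad S_\theta f(t)=\int_\R D(\theta+iu)f(t+u)\,du,\quad R_\phi f(t)=f(t+i\phi).
$$
For an $\iota$-chain $c$ and $t\in\R^k$ put $t_{k+1}=\eps t_1$ and
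\begin{equation}\label{tu}
\begin{gathered}
u_j=t_{j+1}-T_{\ell_j}t_j,\qquad \Phi_j=\log w_{\ell_j}(t_j),\qquad\Phi=\sum\Phi_j,\\
\varpi=\prod D(\theta_j+iu_j)\,dt_1\wedge\dots\wedge dt_k,\qquad I_c(s)=\int_{\R^k}e^{-s\Phi}\varpi .
\end{gathered}
\end{equation}
In the variable $e^t$, the maps $T_\ell$, $t\mapsto t+u$ and $t\mapsto-t$ are M\"obius maps with matrices $a_\ell$, $b_u$ and $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Given $u$, the point $t_1$ is the fixed point of a contraction, whose derivative there is $\eps e^{-\Phi}$. Hence $t\mapsto u$ is a diffeomorphism with Jacobian $\pm(1-\eps e^{-\Phi})$, and
\begin{equation}\label{trace}
e^{\Phi/2}+\eps e^{-\Phi/2}=\tr\bigl(J^{(1-\eps)/2}b_{u_k}a_{\ell_k}\cdots b_{u_1}a_{\ell_1}\bigr).
\end{equation}
In particular,~\eqref{tu} agrees with~\eqref{Ic} for $\iota=\id$. Define
\begin{equation}\label{Zi}
-\log Z_\iota(s)=\sum_{(\gamma,L)}\frac{\ell_\gamma}L\,\frac{e^{-sL}}{1-\eps e^{-L}}+\sum_c\frac{I_c(s)}{k(c)} .
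\end{equation}
The first sum is over closed geodesics $\gamma$ and times $L>0$ at which the flow on $\gamma$ coincides with $\iota_*$. The second is over $\iota$-chains. Thus $Z_\id=Z$.

\begin{lemma}\label{conv}
There are $s_0$ and $C$ such that, for $\Re s\geq s_0$ and $R\geq0$, the absolute values of the terms of length at least $R$ in~\eqref{Zi} add up to at most $C|s|^2e^{-(\Re s-s_0)R}$.
\end{lemma}

\begin{proof}
Fix a geodesic triangulation of $M$. A geodesic of length $R$ crosses $O(R+1)$ edges, if we let it pass all vertices on one chosen side. Hence the numbers of closed geodesics and of saddle connections grow at most exponentially with the length.

Let $H$ be the Hardy space $H^2$ of the strip $|\Im t|<\delta\leq1$. The operators $S_\theta$ are Fourier multipliers on $H$, bounded uniformly in $\theta$ and $\delta$. Indeed, $D(\theta+iu)$ is a sum of at most two truncated kernels $\pm(2\pi)^{-1}(a+iu)^{-1}$ and a function with bounded $L^1$ norm.

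Let $r\geq r_0>0$ and $\delta=1/|s|$. In the strip $|w_r(t)^{-s}|\leq Cw_r(\Re t)^{-\Re s}$. Moreover, $T_r$ maps horizontal lines to graphs of bounded slope in a rectangle $|\Re t|\leq C$, $|\Im t|\leq q\delta$, with $q<1$. Subharmonicity of $|f|^2$ gives $\|A_r\|\leq Ce^{-(\Re s-1/2)r}$. The Cauchy formula on a slightly larger rectangle writes $A_r$ as an integral of rank one operators, so its trace norm is at most $C|s|^2e^{-r\Re s}$.

Now $I_c=\Tr(A_{\ell_1}S_{\theta_1}\cdots A_{\ell_k}S_{\theta_k}E)$, where $Ef(t)=f(\eps t)$. For non-geometric angles this is the integral of the kernel over the diagonal, and geometric angles are strong limits. Therefore $|I_c|\leq C^k|s|^2e^{-(\Re s-1/2)L(c)}$, and the lemma follows.
\end{proof}

Consider the operator on $\bigoplus_\sigma H$ with blocks
\begin{equation}\label{U}
(\mathcal U_s)_{\sigma\sigma'}=A_{\ell_\sigma/2}\,S_{\theta(\sigma,\sigma')}\,A_{\ell_{\sigma'}/2}
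\end{equation}
if $\sigma'$ starts where $\sigma$ ends, and zero otherwise. The same estimates show that for large $\Re s$ it is of trace class, of norm less than one, and $\Tr\mathcal U_s^k=\sum_{k(c)=k}I_c$. So the last factor in~\eqref{Z} is $\det(1-\mathcal U_s)$.

\subsection{Sum over broken geodesics}

Until further notice $s$ is real and large, and $\lambda=s(s-1)$. Let $x,y$ be regular points of $M$. A \emph{broken geodesic} $\gamma$ from $x$ to $y$ consists of $k+1\geq1$ consecutive geodesic segments, of lengths $\ell_0,\dots,\ell_k$, that meet $P$ exactly at the $k$ inner vertices. Let $\theta_1,\dots,\theta_k$ be the angles at these vertices and $|\gamma|=\sum\ell_j$. Put
\begin{equation}\label{Gg}
\begin{aligned}
G_\gamma&=\frac1{4\pi}\langle A_{\ell_0}S_{\theta_1}A_{\ell_1}\cdots S_{\theta_k}A_{\ell_k}1\rangle\\
&=\frac1{4\pi}\int_{\R^{k+1}}\prod_{j=0}^kw_{\ell_j}(t_j)^{-s}\prod_{j=1}^kD(\theta_j+iu_j)\,dt,
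\end{aligned}
\end{equation}
where now $u_j=t_j-T_{\ell_{j-1}}t_{j-1}$. For $k=0$ this is Heine's integral for the Green function $G_0(\ell_0)=Q_{s-1}(\cosh\ell_0)/2\pi$ of the hyperbolic plane.

The variables $t_j$ are imaginary angles. In the disk model let $\mathcal P(x,\xi)=(1-|x|^2)/((\xi-x)(\xi^{-1}-\bar x))$ be the Poisson kernel. A direction $\zeta$ at $x$, with unit vector $e(\zeta)$, determines the boundary point $\xi$ from which the corresponding geodesic comes, and $\nabla_x\log\mathcal P=-e(\zeta)$. These relations extend to complex $\zeta$ and $\xi$. Take a segment of length $r$ from $x$ to $q$. The point $\xi$ whose direction makes the angle $it$ with the segment at $x$ gives the angle $iT_rt$ at $q$, and
\begin{equation}\label{Poisson}
w_r(t)^{-s}dt=-\mathcal P(x,\xi)^{1-s}\,\mathcal P(q,\xi)^s\,d\xi/\xi .
\end{equation}
As $t$ runs over $\R$, the point $\xi$ runs over an arc joining the two poles of $\mathcal P(x,\cdot)$. The form~\eqref{Poisson} vanishes to high order at both ends.

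Let $\xi$ be the boundary point determined by $t_0$ in a chart at $x$, and $\xi'$ the one determined by $T_{\ell_k}t_k$ in a chart at $y$. We write $G_\gamma[v]$ for the integral~\eqref{Gg} with an additional factor $v(\xi,\xi')$.

Fix $R$ and consider only $|\gamma|\leq R+1$. There are boundedly many such $\gamma$ for each $(x,y)$. Constants $C,N$ may depend on $R$. Let $a=\min(\frac12,m_1,\dots,m_n)$, and let $r(x)=\min(1,\operatorname{dist}(x,P))$.

\begin{lemma}\label{est}
For $|\gamma|\geq\delta>0$ we have $|G_\gamma|\leq Cs^Ne^{-s|\gamma|}$ and $|\nabla_xG_\gamma|\leq Cs^Ne^{-s|\gamma|}r(x)^{a-1}$.
\end{lemma}

\begin{proof}
By~\eqref{Poisson}, $\nabla_xG_\gamma=(s-1)G_\gamma[e(\zeta)]$, and $e(\zeta)=O(e^{|t_0|})$. Use the coordinates $t_0,u_1,\dots,u_k$. The kernels $D(\theta_j+iu_j)$ are distributions of order one in separate variables, bounded uniformly in $\theta_j$. At the cost of a factor $Cs^Ne^{-s|\gamma|}$ we may thus replace them by $e^{-a|u_j|}$, and $w^{-s}$ by $w^{-2}$.

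Only the first and last segments can be short, and a short segment has a neighbour whose length is bounded below. If $\ell_0=r$ is small, then $e^{-a|u_1|}\leq e^{a|t_1|-a|T_rt_0|}$, where $e^{|T_rt|}\asymp\min(e^{|t|},1/r)$, while $w_r\asymp1+re^{|t|}$. The integral over $t_0$ is then $O(e^{a|t_1|})$, or $O(r^{a-1}e^{a|t_1|})$ with the factor $e^{|t_0|}$. A short last segment is controlled by $e^{-a|u_k|}$.
\end{proof}

Broken geodesics appear and disappear as $x$ and $y$ move. By compactness, for $(x,y)$ near $(x_0,y_0)$ each of them is uniformly close to exactly one broken geodesic $\gamma_0$ from $x_0$ to $y_0$. Those close to $\gamma_0$ form the \emph{cluster} of $\gamma_0$.

\begin{lemma}\label{cluster}
Let $|\gamma_0|>0$, and let $v$ be holomorphic near the product of the closed arcs traced by $\xi$ and $\xi'$ for $\gamma_0$. Then the sum of $G_\gamma[v]$ over the cluster of $\gamma_0$ is continuous in $(x,y)$ and is annihilated by $\Delta+\lambda$ in each variable.
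\end{lemma}

\begin{proof}
By the Cauchy formula we may assume $v=v_1(\xi)v_2(\xi')$. Shifting the contour gives, for small real $\phi$,
\begin{equation}\label{shift}
S_{\theta+\phi}=R_\phi(S_\theta-\chi)=(S_\theta-\chi)R_\phi .
\end{equation}
Here $\chi=1$ if $\theta\equiv\pm\pi$ and $\pm\phi<0$, and $\chi=0$ otherwise.

Keep $y=y_0$ and move $x$. Let $q_1,\dots,q_p$ be the vertices of $\gamma_0$ up to and including the first non-geometric one; if there is none, $q_p=y$. They develop onto one line. A member of the cluster goes straight from $x$ to some $q_j$, $j\le p$, and then follows $\gamma_0$. Let $\theta_j+\phi_j$ be its angle at $q_j$, and $\chi_j$ the corresponding number in~\eqref{shift}. The point $q_j$ can be passed on the side where $x$ lies exactly when $\chi_j=1$. So the $j$th member exists exactly when $\chi_1\cdots\chi_{j-1}=1$.

Put $\mathcal E_j(f)=\frac1{4\pi}\langle v_1A_{\operatorname{dist}(x,q_j)}R_{\phi_j}f\rangle$, with the distance measured in the developed picture, and $f_j=A_{\ell_j}S_{\theta_{j+1}}\cdots A_{\ell_k}v_2$. By~\eqref{Poisson} and Cauchy's theorem, $\mathcal E_j(A_{\ell_j}f)=\mathcal E_{j+1}(f)$. Thus~\eqref{shift} shows that the $j$th member contributes
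$$
\chi_1\cdots\chi_{j-1}\bigl(\mathcal E_j(S_{\theta_j}f_j)-\chi_j\,\mathcal E_{j+1}(S_{\theta_{j+1}}f_{j+1})\bigr).
$$
Here $\chi_p=0$, and $S_{\theta_p}f_p$ is to be read as $v_2$ if $q_p=y$. The sum telescopes to $\mathcal E_1(S_{\theta_1}f_1)$, which is a smooth solution in $x$ by~\eqref{Poisson}.

The second form of~\eqref{shift} gives the same conclusion in $y$. Applying this to every member of the cluster at every nearby pair of points, we see that the sum is a solution in each variable separately. It is locally bounded, as in Lemma~\ref{est}, and so it is locally Lipschitz by interior gradient estimates.
\end{proof}

Let $G(x,y)$ be the kernel of $(\Delta+\lambda)^{-1}$. Let $\chi_R$ be a smooth function equal to $1$ on $[0,R]$ and to $0$ on $[R+\frac12,\infty)$.

\begin{proposition}\label{Green}
Uniformly in $x$ and $y$,
$$
G(x,y)=\sum_\gamma\chi_R(|\gamma|)G_\gamma+O(s^Ne^{-sR}).
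$$
\end{proposition}

\begin{proof}
Fix $y$ and call the sum $G^R(x)$. The lengths of the members of a cluster agree to first order along the line in the previous proof. Hence $G^R$ is $C^{1,1}$ away from $y$ and the cone points. Near the cone points it is bounded and lies in $H^1$ by Lemma~\ref{est}. Since points have zero capacity, $(\Delta+\lambda)G^R=\delta_y+F$ for the Friedrichs Laplacian, where $F$ collects the terms with derivatives of $\chi_R$. By Lemma~\ref{est}, $|F|\leq Cs^Ne^{-sR}/r(x)$. It remains to apply the resolvent to $F$, noting that $1/r\in L^{3/2}$ and that $G(x,\cdot)$ is bounded in $L^3$ uniformly in $x$ and $s\geq2$.
\end{proof}

\section{Determinant of Laplacian}\label{SecD}

Theorem~\ref{T1} will follow from the trace formula below. Put
$$
\mathcal T_\iota(s)=\int_MG(x,\iota x)\,dx,
$$
where for $\iota=\id$ the term $G_0(\operatorname{dist}(x,y))$ is subtracted before setting $y=x$. The constant term of $G_0(d)$ as $d\to0$ depends on $s$ through $-\psi(s)/2\pi$, with $\psi=\Gamma'/\Gamma$. Therefore
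\begin{equation}\label{res}
\Tr\bigl(\iota^*(\Delta+\lambda)^{-2}\bigr)=-\partial_\lambda\Bigl(\mathcal T_\iota(s)-\frac{1+\eps}2\,\frac{|M|}{2\pi}\psi(s)\Bigr).
\end{equation}

\begin{proposition}[Trace formula]\label{TF}
For large $\Re s$ we have $(2s-1)\mathcal T_\iota=Z_\iota'/Z_\iota+E_\iota$. Here $E_\iota=|\partial\Omega|/2$ for the reflection, and
\begin{equation}\label{E}
E_\id(s)=\sum_{j=1}^n\int_0^\infty\frac{e^{-s\tau}}{1-e^{-\tau}}\Bigl(\coth\frac{m_j\tau}2-\frac1{m_j}\coth\frac\tau2\Bigr)d\tau .
\end{equation}
\end{proposition}

\begin{proof}
\emph{A primitive of the Green function.} Call a broken geodesic from $x$ to $\iota x$ a \emph{loop}, and identify the charts at its ends by $\iota$. Let $\omega,\omega'$ be its initial and final directions. The directions at $x$ of $\xi$ and $\xi'$ are $\zeta=\omega+it_0$ and $\zeta'=\omega'+i\eps T_{\ell_k}t_k$. Call the loop \emph{smooth} if $\omega=\omega'$. The vector
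$$
K=\frac{e\bigl((\zeta+\zeta'+\pi)/2\bigr)}{\sin\bigl((\zeta-\zeta')/2\bigr)}
$$
is the value at $x$ of the Killing field of the unit translation from $\xi$ to $\xi'$. It satisfies $K\cdot e(\zeta)=1$ and $K\cdot e(\zeta')=-1$. Hence, for real and then for complex $\xi\neq\xi'$,
$$
\operatorname{div}\bigl(K\,\mathcal P(x,\xi)^{1-s}\mathcal P(x,\xi')^s\bigr)=(2s-1)\,\mathcal P(x,\xi)^{1-s}\mathcal P(x,\xi')^s .
$$
By~\eqref{Poisson}, $\operatorname{div}G_\gamma[K]=(2s-1)G_\gamma$ for a non-smooth loop whose angles $\theta_1,\theta_k$ are not geometric. These two angles are geometric only on finitely many analytic arcs: they are nonconstant in $x$, unless $k=1$ and the two segments coincide, in which case $\theta_1=0$.

Let $V(x)=\sum\chi_R(|\gamma|)G_\gamma[K]$, summed over non-smooth loops. Let $\mathcal G$ be the finite graph consisting of the cone points, the base points of smooth loops of length at most $R+1$, and, if $\eps=-1$, the curve $\partial\Omega$. By Lemma~\ref{cluster}, $V$ is continuous off $\mathcal G$.

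Put $u_0=t_0-\eps T_{\ell_k}t_k$, so that $\zeta-\zeta'=\omega-\omega'+iu_0$. As after~\eqref{tu}, the functions $u_0,\dots,u_k$ are coordinates on $\R^{k+1}$. So the singular factor of $K$ is one more distribution in a separate variable. The proof of Lemma~\ref{est} gives $|G_\gamma[K]|\leq Cs^Ne^{-s|\gamma|}r(x)^{a-1}$ for $|\gamma|\geq\delta$. Together with Proposition~\ref{Green} this shows that
$$
(2s-1)\mathcal T_\iota=\int_{M\setminus\mathcal G}\operatorname{div}V+O(s^Ne^{-sR}).
$$
We evaluate the integral by the divergence theorem.

\emph{Smooth loops.} Let $\gamma_0$ be a smooth loop at an inner point of an edge of $\mathcal G$, with $\omega=\omega'=0$. Let $b$ be the signed distance from $x$ to the edge, positive on the left. For all members of the cluster, $\omega-\omega'$ has the sign of $-b$.

Let $K_\eta$ be $K$ with $\zeta,\zeta'$ replaced by $\zeta-\eta,\zeta'+\eta$. In the coordinates $u_0,\dots,u_k$ we see that each $G_\gamma[K_\eta]$ has a limit as $(b,\eta)\to0$ with $\pm b>0$, $\pm\eta\geq0$. For fixed $\eta\neq0$ the sum over the cluster is continuous at $b=0$, by Lemma~\ref{cluster}. Hence the limits of $\sum G_\gamma[K]$ as $b\to\pm0$ equal $\lim_{\eta\to\pm0}G_{\gamma_0}[K_\eta]$. As $\eta\to+0$,
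$$
\frac1{\sin(iu_0/2+\eta)}-\frac1{\sin(iu_0/2-\eta)}\to4\pi\delta(u_0).
$$
Taking normal components, we find that $\gamma_0$ contributes
$$
4\pi\chi_R(|\gamma_0|)\,G_{\gamma_0}[\delta(u_0)\cosh t_0]
$$
per unit length of the edge.

If $k=0$ and $|\gamma_0|=L$, this is $\chi_R(L)e^{-sL}/(1-\eps e^{-L})$, to be integrated over a closed geodesic of length $\ell_\gamma$. If $k\geq1$, the loop amounts to an $\iota$-chain $c$ with a point on $\sigma_1$, at a distance $r$ from its start. In the variables~\eqref{tu} the contribution is $\chi_R(L(c))\int\cosh(T_rt_1)e^{-s\Phi}\varpi$. Since $\cosh T_rt=\partial_r\log w_r(t)$, integration over $r$ replaces $\cosh T_rt_1$ by $\Phi_1$. In the sum over all chains we may replace $\Phi_1$ by $\Phi/k$, by cyclic symmetry. We obtain exactly the terms of $Z'_\iota/Z_\iota$, multiplied by $\chi_R$ of their lengths.

\emph{Short loops.} Loops of length at least $\delta$ give no flux at the cone points in the limit. The shorter ones are the loops of the infinite cone. For $\iota=\id$ they contribute~\eqref{E}; see Appendix~\ref{App}.

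Let $\iota$ be the reflection. Near $\partial\Omega$ there is one short loop, with $\omega'=\omega+\pi$. Its field tends to $\frac1{4\pi}e(\omega)\int dt/\cosh t=e(\omega)/4$, directed towards $\partial\Omega$. The two sides contribute $|\partial\Omega|/2$.

Consider a small circle around a corner. For the loop through the corner, the flux density depends on $x$ only through $\theta_1$, which runs twice over a period of $D$. This flux vanishes, because $D(\theta+iu)$ has mean zero in $\theta$ for $u\neq0$. The loops with $k=0$ are parametrized by the angle in $(-\pi,\pi)$ that they subtend at the corner, and their total flux does not depend on the cone angle. At a smooth boundary point this flux tends to zero with the radius. So corners contribute nothing.

\emph{Conclusion.} By Lemma~\ref{conv}, the difference of the two sides of the trace formula is $O(e^{-sR})$ as $s\to+\infty$, for every $R$. By the same lemma and~\eqref{res}, it is holomorphic and polynomially bounded in a right half-plane. By the Phragm\'en--Lindel\"of principle it vanishes.
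\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1} and Corollary~\ref{C1}]
Put $\kappa=s-\frac12$. We have
\begin{equation}\label{Mellin}
\log\Gamma_m(s)=\partial_z\Big|_{z=0}\frac1{\Gamma(z)}\int_0^\infty\tau^{z-1}e^{-s\tau}\,\frac{\coth(m\tau/2)}{1-e^{-\tau}}\,d\tau .
\end{equation}
So the $j$th term of~\eqref{E} is $-\partial_s(\log\Gamma_{m_j}-m_j^{-1}\log\Gamma_1)$. For $m=1$ the double series is $2\zeta_H(z-1,s)-(2s-1)\zeta_H(z,s)$, where $\zeta_H$ is the Hurwitz zeta function. This gives $\partial_s(\log\Gamma_1-\kappa^2)=-(2s-1)\psi(s)$. By the Gauss--Bonnet theorem, $|M|/2\pi=2g-2+n-\sum1/m_j$. Now~\eqref{res} and Proposition~\ref{TF} show that the logarithms of the two sides of~\eqref{det} have the same second derivative in $\lambda$.

By~\eqref{Mellin}, the logarithm of the right side is
$$
\frac{|M|}{4\pi}\kappa^2(1-\log\kappa^2)+c_0\log\kappa^2+O(\kappa^{-2}),\qquad\kappa\to+\infty,
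$$
with a constant $c_0$, and the expansion can be differentiated. Thus $\Tr(\Delta+\lambda)^{-2}=|M|/4\pi\kappa^2+c_0\kappa^{-4}+O(\kappa^{-6})$. Taking the Mellin transform, we get near $z=0$
$$
\Tr(\Delta+\lambda)^{-z}=\frac{|M|\kappa^{2-2z}}{4\pi(z-1)}+c_0\kappa^{-2z}+O(z\kappa^{-2-2z}).
$$
Hence the logarithm of the left side of~\eqref{det} has the same asymptotics, and the two sides are equal. The corollary follows, since the left side is an entire function of $s(s-1)$ whose zeros are given by the spectrum.
\end{proof}

\section{Chains that cannot cancel}\label{SecC}

Let $c$ be an $\iota$-chain of length $L$. The function $I_c$ is the Laplace transform of the distribution $\Theta_c(\tau)=\Phi_*\varpi$, supported in $\tau\geq L$.

The right side of~\eqref{trace} is an even combination of all the functions $e^{(\pm u_1\pm\dots\pm u_k)/2}$ with positive coefficients. It is proper and strictly convex, and its restrictions to the coordinate subspaces are critical only at $u=0$. So $\Theta_c$ is real analytic for $\tau>L$, by the calculus of analytic wave front sets~\cite[Section 8.5]{Hormander}.

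Put $\tau=L+\rho^2$ and $u=\rho w$, and write $\Phi-L=\rho^2Q_\rho(w)$. Then
\begin{equation}\label{germ}
\Theta_c(\tau)=\frac{\rho^{k-2}}{1-\eps e^{-\tau}}\int_{\R^k}\delta\bigl(1-Q_\rho(w)\bigr)\prod D(\theta_j+i\rho w_j)\,dw .
\end{equation}
For small $\rho$ each factor $D$ is holomorphic, or is a holomorphic function divided by $\rho(w_j\mp i0)$. In polar coordinates we see that~\eqref{germ} is meromorphic in $\rho$ near $0$. We continue $\Theta_c$ below the point $L$, to $\rho=-i|\rho|$, and then along the lower side of the interval $(0,L)$.

Call $c$ \emph{unbalanced} if some $\ell_j>L/2$, and a \emph{pair} if $k=2$ and $\ell_1=\ell_2$.

\begin{proposition}\label{key}
For unbalanced chains and for pairs this continuation exists, it is analytic on an interval $(0,\tau_0)$, and the limit
$$
\mathcal N(c)=\lim_{\tau\to+0}\tau^2\,\Re\,\Theta_c(\tau)
$$
exists. For unbalanced chains, and for pairs with $\eps=-1$, we have $\mathcal N(c)=0$. For pairs with $\eps=1$ we have $\mathcal N(c)\geq0$, with strict inequality if $\sigma_2$ is the reverse of $\sigma_1$.
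\end{proposition}

\subsection{Pairs}

\begin{proof}[Proof of Proposition~\ref{key} for pairs]
Let $\ell_1=\ell_2=\ell$, $\phi_j=iu_j$, and let $X$ be half of the quantity~\eqref{trace}. For $\tau$ slightly less than $L$, formula~\eqref{germ} gives
$$
\Theta_c=\tfrac14e^{\tau/2}F,\qquad F=\int\delta\bigl(X(\tau)-X(\phi)\bigr)D(\theta_1+\phi_1)D(\theta_2+\phi_2)\,d\phi_1d\phi_2 .
$$
This is an integral over a real oval around $\phi=0$, with the poles bypassed. Put $C=\cosh\frac\ell2$, $S=\sinh\frac\ell2$ and $\phi_{1,2}=p\pm q$. Then
$$
X=C^2\cos p+S^2\cos q\quad(\eps=1),\qquad X=\sinh\ell\cos\frac{\phi_1}2\cos\frac{\phi_2}2\quad(\eps=-1).
$$
As $\tau$ decreases to $0$, the ovals stay smooth and expand inside the square $|\phi_j|<\pi$. Once a line $\phi_j=\mathrm{const}$ has touched the oval, it crosses all later ovals transversally at two points. So the continuation is an integral over the oval with indentations, plus small circles around poles that lie on the oval. The integrand is real, so the indentations and circles contribute imaginary terms. Thus, except for finitely many $\tau$, $\Re F$ is the principal value integral over the oval.

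Let $\eps=-1$. In the variables $x_j=\cos(\phi_j/2)$, the principal value has the form $\int f_1(x)f_2(X/(x\sinh\ell))\,dx/x$. Near $0$ the $f_j$ are smooth, with $f_j=O(1/x)$ and $f_j'=O(1/x^2)$. Hence $\Re F=O(\tau^{-1}|\log\tau|)$ and $\mathcal N(c)=0$.

Let $\eps=1$ and $z=X-1\sim\tau^2/8$. The limit oval $C|\sin\frac p2|=S\cos\frac q2$ has two vertices, $(p,q)=(0,\pm\pi)$. Elsewhere $|dp/dq|<1$, so it is transversal to all the lines of poles. That part of the principal value stays bounded, even if a pole of one factor collides with a pole of the other.

Let $\nu(\theta)=\pm1$ if $\theta\equiv\pm\pi$, and $\nu(\theta)=0$ otherwise. Near the vertex $(0,\pi)$ put $q=\pi-q'$. To leading order the oval is $Sq'=\sqrt{2z}\cosh w$, $Cp=\sqrt{2z}\sinh w$, and the integrand is $-\nu(\theta_1+\pi)\nu(\theta_2-\pi)/4\pi^2(q'^2-p^2)$. We have $d\phi_1d\phi_2=2\,dp\,dq$ and
$$
\int_\R\frac{SC\,dw}{C^2\cosh^2w-S^2\sinh^2w}=\ell .
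$$
So this vertex contributes $-\nu(\theta_1+\pi)\nu(\theta_2-\pi)\,\ell/4\pi^2z+O(z^{-1/2})$ to $F$. Adding the other vertex, we get
$$
\mathcal N(c)=-\frac{\ell}{2\pi^2}\bigl(\nu(\theta_1+\pi)\nu(\theta_2-\pi)+\nu(\theta_1-\pi)\nu(\theta_2+\pi)\bigr).
$$
One of these products could equal $+1$ only if one angle were $0$ and the other $\pm2\pi$. But $\theta_1\equiv0$ if and only if $\theta_2\equiv0$, as both say that $\sigma_2$ is the reverse of $\sigma_1$, and $2\pi\not\equiv0$ at a point of $P$. Hence $\mathcal N(c)\geq0$. If $\theta_1\equiv\theta_2\equiv0$, then $\mathcal N(c)=\ell/\pi^2$.
\end{proof}

\subsection{Unbalanced chains}

\begin{proof}[Proof of Proposition~\ref{key} for unbalanced chains]
We represent the continuation as a period of $\varpi/d\Phi$ in the complex variables $t_j=x_j-iy_j$ of~\eqref{tu}.

\emph{The contour.} Let $\Sigma=\{x\geq0,\ 0\leq y\leq\pi\}$. Let $\mathcal C_j$ consist of the segment $[i\pi,-i\pi]$ and the two horizontal legs $\pm(x-i\pi)$, $x>0$, continued as long as $w_{\ell_j}>0$. On $\mathcal C_j$ the function $\Phi_j\leq\ell_j$ is real, and $\Im\Phi_j<0$ inside $\pm\Sigma$. The map $T_{\ell_j}$ has derivative $e^{-\Phi_j}>0$ on $\mathcal C_j$. It maps each leg into its own horizontal ray, fixes $0$ and $\pm i\pi$, and moves the other points of the segment towards $0$. Put $\mathcal C=\prod\mathcal C_j$. The set $\mathcal C\cap\{\Phi\geq0\}$ is compact.

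Call $j$ \emph{active} at a point of $\mathcal C$ if the $j$th factor of $\varpi$ has a pole there. Then $iu_j$ is real. Let $e_j$ be its sign; if $u_j=0$ and $\theta_j\equiv\pm\pi$, let $e_j=\mp1$. The displacement $t\mapsto t+(1+i)h$, with $h\in\R^k$, changes $u_j$ to first order by $(1+i)d_j$, where
$$
d_j=h_{j+1}-e^{-\Phi_j}h_j,\qquad h_{k+1}=\eps h_1 .
$$
Along the contours, $x$ is a nondecreasing function of $y$. Therefore, on $\mathcal C$, we have $e_j\Re u_j\geq0$ near a pole with $u_j\neq0$, and $\Re u_j\,\Im u_j\leq0$ everywhere. So a small displacement with $e_jd_j\geq \mathrm{const}\cdot(|h_j|+|h_{j+1}|)>0$ takes $\mathcal C$ off the $j$th pole.

At each point of $\mathcal C$ with $\Phi>0$ we choose two vectors $h'$ and $h$.
\begin{itemize}
\item The vector $h'$ has $e_jd_j>0$ for all active $j$. It exists since the linear map $h\mapsto d$ is invertible.
\item The vector $h$ has $\operatorname{sign}h_j=\operatorname{sign}y_j$ for all $j$, and $e_jd_j>0$ for all active $j$ except those with $y_j=y_{j+1}=0$.
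\end{itemize}
To see that $h$ exists, note that the condition on $d_j$ is automatic if $y_jy_{j+1}\leq0$. Otherwise it reads $|h_{j+1}|>e^{-\Phi_j}|h_j|$ if $e_jy_j>0$, and the reverse inequality if $e_jy_j<0$. Such a cyclic system can be inconsistent only if all $k$ inequalities are present and point the same way. If all are of the first kind, it is solvable since $e^{-\Phi}<1$. If all are of the second kind, then $|y_{j+1}|\leq|\Im T_{\ell_j}t_j|\leq|y_j|$ for all $j$. This forces all $|y_j|=\pi$, contrary to $\Phi>0$.

\emph{The continuation.} Fix a small generic $\delta>0$. A partition of unity on $\mathcal C_\delta=\mathcal C\cap\{\delta\leq\Phi\leq L-\delta\}$ turns these choices into Lipschitz fields $h,h'$. The field $h$ vanishes nowhere, $h_jy_j\geq0$, and $h_j$ is supported away from $y_j=0$. For $0<\eta\ll\mu_0\ll1$, the $(k+1)$-dimensional chain of integration
$$
\mathcal B=\{t+(1+i)(\mu h+\eta h'):\ t\in\mathcal C_\delta,\ 0\leq\mu\leq\mu_0\}
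$$
avoids the poles. We have $\Im\Phi\leq C\eta$ on $\mathcal B$, $|\Im\Phi|\leq C\eta$ on its bottom $\mu=0$, and $\Im\Phi\leq-\delta'$ on its top, with $\delta'>0$ independent of $\eta$. By Stokes' theorem
$$
\Pi(\tau)=\frac1{2\pi i}\int_{\partial\mathcal B}\frac{\varpi}{\Phi-\tau}
$$
does not depend on small $\eta$. So it is holomorphic for $2\delta<\Re\tau<L-2\delta$, $-\delta'<\Im\tau<0$. By the Leray residue formula it equals $\int_{\mathcal Z_\tau}\varpi/d\Phi$, where $\mathcal Z_\tau=\mathcal B\cap\{\Phi=\tau\}$, taken in general position, is a compact cycle.

Above the real axis the same integral vanishes. So the boundary value of $\Pi$ from below is the jump of the Cauchy integral over the bottom, that is, $\pm\Phi_*(\varpi|_{\mathcal C})$. Near $\Phi=L$ we have $\mathcal C=i\R^k$, and $h'$ replaces $iu_j$ by $iu_j\mp i0$ when $\theta_j\equiv\pm\pi$. This is~\eqref{germ} at $\rho=-i|\rho|$. Hence $\pm\Pi$ is the required continuation. Taking $\delta$ and $\Re\tau$ small, we may assume that $\mathcal Z_\tau$ lies in any given neighbourhood of the compact set $\mathcal K=\mathcal C\cap\{\Phi=0\}$.

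\emph{Transversality.} We claim that at a point of $\mathcal K$, the differentials $d\Phi$ and $du_j$, $j\in\mathcal J$, are independent for every set $\mathcal J$ of fewer than $k$ active indices. Fixing these $u_j$ links the variables into blocks of consecutive indices. Each block has one free variable, and $\Phi$ is a sum of functions of the separate blocks.

If one variable of a block is on an open leg, then all of them are, and its function has nonzero derivative. Otherwise all variables of the block are imaginary. Its function is then minus the logarithm of the derivative of a composition of hyperbolic translations, rotations and possibly a reflection, acting on the circle. So it equals $\log(\cosh d+\sinh d\cos(y-y_0))$, where $d$ is the distance between the ends of a broken line whose sides are the lengths in the block. Its critical values are $\pm d$.

A dependence would thus give $0=\Phi=\sum\pm d$, summed over the blocks. This is impossible: by the triangle inequality, the block with the longest segment has $d$ larger than the sum of all the others. The claim follows.

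Call a point of $\mathcal K$ a \emph{corner} if all $k$ indices are active. Near a corner, $\Phi$ and any $k-1$ of the $u_j$ are coordinates, so there are finitely many corners. Away from them, a partition of unity gives a vector field near $\mathcal K$ that is tangent to the poles and lifts $\partial_\tau$. Transporting by its flow shows that the period of a cycle which stays away from the corners is holomorphic at $\tau=0$.

\emph{The corners.} Put $f=e^{\Phi/2}+\eps e^{-\Phi/2}-1-\eps$. By~\eqref{trace} this is a holomorphic function of $u$, and $df=\frac12e^{\Phi/2}(1-\eps e^{-\Phi})\,d\Phi$. Comparing with the Jacobian of $t\mapsto u$, and using the claim, we see that all $\partial f/\partial u_j$ are nonzero at a corner $u^0$. So there are coordinates $v_j=(u_j-u_j^0)\cdot(\text{unit})$ in which $f=\sum v_j$. Near the corner the fibre $\Phi=\tau$ is identified with $\{\sum v_j=z\}$, where $z=f(\tau)$, and
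$$
\frac{\varpi}{d\Phi}=\pm\frac{e^{\tau/2}}{2(2\pi i)^k}\,\frac{(1+O(v))\,dv_1\wedge\dots\wedge dv_k}{v_1\cdots v_k\;df}.
$$

Cut $\mathcal Z_\tau$ along a fixed small sphere $|v|=r$, where $|z|\ll r$. The cut is a $(k-2)$-cycle that bounds in $(\mathbb C^*)^k$. Near the sphere, the fibre without the poles is isotopic to $Y=\{\sum v_j=0\}\cap(\mathbb C^*)^k$, which retracts onto its intersection with the sphere. By Brieskorn's theorem~\cite{Brieskorn}, the integral cohomology of the complement of a hyperplane arrangement is free and is generated as a ring by the logarithmic differentials of the defining linear forms. Hence $H_*(Y)\to H_*((\mathbb C^*)^k)$ is injective, and the cut bounds near the sphere. Thus $\mathcal Z_\tau$ is the sum of a cycle away from the corners and of closed cycles in small balls around them. For $k=1$ this is obvious.

On $\{\sum v_j=z\}$, the form $z\,dv_1\wedge\dots\wedge dv_k/(v_1\cdots v_k\,df)$ equals $\sum_j\pm\bigwedge_{l\neq j}d\log v_l$. Its periods lie in $(2\pi i)^{k-1}\Z$. A cycle in the ball is continued to all smaller $z\ne0$ by scaling $v$, so its period is
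$$
\tfrac12e^{\tau/2}\Bigl(\frac{N_0}{2\pi i\,z}+O(1)\Bigr),\qquad N_0\in\Z .
$$
For real $\tau$ the singular term is purely imaginary. So $\Re\,\Theta_c$ stays bounded as $\tau\to+0$, and $\mathcal N(c)=0$.
\end{proof}

\section{Isospectral sets}\label{SecI}

It suffices to prove Theorem~\ref{T2} separately for closed surfaces, for the Neumann condition, and for the Dirichlet condition. Fix an isospectral family of one of these kinds. Let $M$ be $\Omega$ in the first case and its double, with reflection $\iota$, in the other two. The Neumann and Dirichlet problems are the even and odd parts of $\Delta$. They correspond to the upper and lower signs below. In the closed case the terms with $\iota$ are omitted.

Let $\Theta_\id$ and $\Theta_\iota$ be the inverse Laplace transforms of the series~\eqref{Zi}. By Lemma~\ref{conv} they can be computed term by term. By~\eqref{res},~\eqref{Mellin} and Proposition~\ref{TF}, the distribution
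$$
\mathcal W(\tau)=\frac{\sum_j\coth(m_j\tau/2)-(2g-2+n)\coth(\tau/2)}{1-e^{-\tau}}+\tau(\Theta_\id\pm\Theta_\iota),\qquad\tau>0,
$$
is the same for the whole family. Its singular support $\mathcal L$ meets every bounded interval in a finite set.

Near $\tau=0$ only the first term of $\mathcal W$ is present. The functions $\coth(m\tau/2)$, $m>0$, are linearly independent, so the genus and the cone angles of $M$ are fixed, cf.~\cite{Ucar}. Hence so is the area. The term $E_\iota$ of the trace formula then fixes $|\partial\Omega|$.

\begin{lemma}\label{hear}
Let $\ell$ be the length of a saddle connection of $M$. Then either $2\ell\in\mathcal L$, or $2\ell$ is a sum of lengths of saddle connections that are strictly shorter than $\ell$.
\end{lemma}

\begin{proof}
Suppose that $2\ell\notin\mathcal L$. Shorter chains contribute analytic terms to $\mathcal W$ near $2\ell$, and closed geodesics contribute point masses. So the sum $\sum\pm\Theta_c/k(c)$ over chains and $\iota$-chains of length $2\ell$ vanishes to infinite order as $\tau\to2\ell+0$. By~\eqref{germ} it vanishes identically near $2\ell$.

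In this sum the chains with $\eps=1$ carry the plus sign, and one of them consists of our saddle connection and its reverse. By Proposition~\ref{key}, the sum must contain a chain that is neither unbalanced nor a pair. Thus $2\ell=\ell_1+\dots+\ell_k$ with $k\geq3$ and all $\ell_j\leq\ell$. If all $\ell_j<\ell$, we are done. Otherwise one of them equals $\ell$, and $2\ell$ is twice the sum of the others.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Below, ``bounded'' and ``finite'' are meant uniformly over the family.

First, the diameter is bounded. By Cheng's comparison theorem~\cite{Cheng}, a unit ball that meets neither $\partial\Omega$ nor the cone points has first Dirichlet eigenvalue at most that of the hyperbolic unit disk. So the spectrum bounds the number of disjoint such balls. The cone points and $\partial\Omega$ are covered by boundedly many unit balls, since $n$, $g$ and $|\partial\Omega|$ are fixed. This bounds the diameters of $\Omega$ and $M$.

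Next, take a Galois branched cover $\widehat M\to M$ with ramification index $m_j$ over each cone point outside $P$, and with no other branching outside $P$. If $P\neq\emptyset$, it exists because the orbifold group of $M\setminus P$ is a free product of cyclic groups. If $P=\emptyset$, it exists by Selberg's lemma. The topological type of the cover can be fixed for the family. The cone points of $\widehat M$ are the preimages of $P$, and its saddle connections have the same set of lengths as those of $M$. The isometry groups of $\widehat M$ and $M$ are finite, so it suffices to show that there are finitely many $\widehat M$.

Let $P\neq\emptyset$. Lemma~\ref{hear}, applied to a shortest saddle connection, shows that all saddle connections have length at least $\frac12\min\mathcal L$. Take a Delaunay triangulation of $\widehat M$ with vertices at the cone points, see e.g.~\cite{GGLSW}. Its triangles are inscribed in circles of radius at most the diameter of $M$. So they range over a compact family of nondegenerate triangles, their number is bounded, and their sides are at most some fixed $R$.

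A geodesic of length at most $R$ therefore crosses boundedly many edges. So the number of distinct lengths $l_1<l_2<\dots\leq R$ of saddle connections is bounded. By Lemma~\ref{hear}, each $2l_i$ lies in $\mathcal L\cap(0,2R]$ or is a sum of boundedly many of $l_1,\dots,l_{i-1}$. By induction on $i$, all the $l_i$ lie in a finite set. Hence there are finitely many triangulated surfaces $\widehat M$.

Let $P=\emptyset$. Here we follow McKean. The smooth surfaces $\widehat M$ have bounded diameter, so they lie in a compact part of the moduli space. Each of them is therefore determined by the lengths, at most some fixed $R$, of a fixed finite system of closed curves in a suitable marking; see~\cite[Chapters 3 and 6]{Buser}. Let $L\leq R$ be such a length. The mass of $\mathcal W$ at $L$ is
$$
L\Bigl(\frac a{1-e^{-L}}\pm\frac b{1+e^{-L}}\Bigr),
$$
where $a>0$ and $b\geq0$ are sums of the ratios $\ell_\gamma/L$. The number of these ratios is bounded, and each is $2/N$ with a bounded integer $N$. So $a$ and $b$ lie in a finite set. Either $L\in\mathcal L$, or the mass vanishes and $\tanh(L/2)=a/b$. In both cases $L$ lies in a finite set. This completes the proof.
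\end{proof}

\appendix
\section{Appendix: Contribution of a cone}\label{App}

Consider the infinite hyperbolic cone of angle $\alpha=2\pi/m$, with $\iota=\id$. For large $s$ the flux of $\sum G_\gamma[K]$ through large circles tends to zero. So the contribution of the vertex in the proof of Proposition~\ref{TF} is $E=(2s-1)\int\sum G_\gamma$, the integral being over the cone.

Let $m\notin\Z$. Put $F_r(\phi)=G_0(d)$, where $\cosh d=\cosh^2r-\sinh^2r\cos\phi$. At distance $r$ from the vertex, the loops with $k=0$ give $F_r(p\alpha)$, $0<|p\alpha|<\pi$. By~\eqref{Poisson}, $\langle A_rR_\phi A_r1\rangle=4\pi F_r(\pi+\phi)$ for small real $\phi$, and hence for imaginary $\phi$. So the loop through the vertex gives $\int D(iu)F_r(\pi+iu)\,du$.

Use the representation $Q_{s-1}(\cosh d)=\int_d^\infty e^{-\kappa\tau}(2\cosh\tau-2\cosh d)^{-1/2}d\tau$, with $\kappa=s-\frac12$. As for the elliptic terms of the Selberg trace formula, integration over $r$ and one integration by parts give, for $\cos\phi<1$,
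$$
(2s-1)\int_0^\infty F_r(\phi)\,2\pi\sinh r\,dr=\int_0^\infty e^{-\kappa\tau}\cosh\frac\tau2\,f_\tau(\phi)\,d\tau,
$$
where $f_\tau(\phi)=1/(\cosh\tau-\cos\phi)$. Now apply the residue theorem to $\frac m2\cot\frac{m\phi}2\,f_\tau(\phi)$ in the strip $|\Re\phi|<\pi$. The poles are $p\alpha$ and $\pm i\tau$, and we obtain
$$
\sum_{0<|p\alpha|<\pi}f_\tau(p\alpha)+\int_\R D(iu)f_\tau(\pi+iu)\,du=\frac{m\coth(m\tau/2)-\coth(\tau/2)}{\sinh\tau}.
$$
For integer $m$ the left side is replaced by $\sum_{p=1}^{m-1}f_\tau(p\alpha)$, and the same identity follows by periodicity. Since the area element is $m^{-1}2\pi\sinh r\,dr$,
$$
E=\int_0^\infty\frac{e^{-s\tau}}{1-e^{-\tau}}\Bigl(\coth\frac{m\tau}2-\frac1m\coth\frac\tau2\Bigr)d\tau,
$$
as stated in~\eqref{E}.

\end{document}
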